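\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Sharp bounds for almost commuting matrices]{Sharp bounds for almost commuting real, complex and quaternionic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost commuting matrices modelled on the two-sphere or two-torus are known to be near commuting matrices with the same time reversal symmetry, provided an index vanishes. We show that the distance is at most $C\delta^{1/2}$, where $\delta$ is the error in the relations. The exponent is optimal in all three symmetry classes.

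For real matrices the theorem holds on polyhedra of dimension up to four, and no further. In particular, three or four almost commuting real symmetric matrices are always near commuting real symmetric matrices. This answers a question of Boersema, Loring and Ruiz. For an arbitrary Hermitian triple over $\C$ or $\HH$, we determine the distance to commuting triples up to a constant factor and an additive error of order $\delta^{1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Approximate representations}

We study the soft sphere and soft torus relations
\begin{align*}
\cS^k_\delta&:\quad H_r^*=H_r,\quad \|[H_r,H_s]\|\le\delta,\quad \|H_1^2+\dots+H_{k+1}^2-I\|\le\delta,\\
\cT_\delta&:\quad U_r^*U_r=U_rU_r^*=I,\quad \|[U_1,U_2]\|\le\delta.
\end{align*}
Norms are operator norms, and $\|A-A'\|=\max_j\|A_j-A'_j\|$ for tuples. The problem is to bound the distance from a representation of these relations to an exact one, independently of the matrix size.

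For two Hermitian matrices with no further relation, such a bound is Lin's theorem \cite{Lin}. Kachkovskiy and Safarov \cite{KS} found its optimal form $C\delta^{1/2}$. On the two-sphere and two-torus there is a $K$-theory obstruction. It was shown to be the only one in \cite{Lor98,ELP,GL} for complex matrices, and by Loring and S{\o}rensen \cite{LS} for real and quaternionic matrices. Those proofs give no rate. The best rates known to us are
\begin{itemize}
\item $\delta^{1/4}$ for the complex sphere, by combining \cite{HL} with \cite{KS} (see \cite[Theorem 2.3]{Her2});
\item $\delta^{2/15}$ for the complex torus, due to Dor-On, Hall and Kachkovskiy \cite{DHK};
\item $\delta^{1/8}$ for pairs of orthogonal or symplectic matrices, due to Herrera \cite{Her2}, following the qualitative theorem of \cite{LS3}.
\end{itemize}
We know of no rate for the real and self-dual theorems of \cite{LS,LS2}. We obtain $\delta^{1/2}$ in all of these cases.

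One can also ask how far such theorems extend in dimension. Over $\C$ the limit is two \cite{Dav,ES}. Over $\R$, Lin's theorem holds for two symmetric matrices \cite{LS2} and fails for five, by Boersema, Loring and Ruiz \cite[\S6]{BLR}. They left the cases of three and four matrices open; see also \cite{CL}. We settle both.

\subsection{Structured matrices}

Let $\A$ be $\R$, $\C$ or $\HH$. We view a matrix over $\R$ or $\HH$ as a complex matrix commuting with an antiunitary $\Theta$, where $\Theta^2=I$ or $\Theta^2=-I$ respectively. A representation of $\cT_\delta$ is \emph{over $\A$} if the real and imaginary parts of each $U_r$ are matrices over $\A$. So the $U_r$ are complex symmetric for $\A=\R$, and self-dual for $\A=\HH$.

For a self-adjoint tuple $A$ over $\A$, put $\delta(A)=\max\|[A_i,A_j]\|$. Let $\dist(A)$ be its distance to the commuting self-adjoint tuples over $\A$.

\subsection{The obstructions}

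For a self-adjoint triple $H$, let
\[
B(H)=\begin{bmatrix}H_3&H_1+iH_2\\H_1-iH_2&-H_3\end{bmatrix}.
\]
This is invertible when $H$ represents $\cS^2_{1/12}$. Over $\C$, the \emph{index} of $H$ is the Bott index, half the signature of $B(H)$. Over $\HH$, the matrix $B(H)$ anticommutes with the conjugation
$\mathcal C=\left[\begin{smallmatrix}0&\Theta\\-\Theta&0\end{smallmatrix}\right]$,
so $iB(H)$ is real and skew-symmetric in an orthonormal basis fixed by $\mathcal C$. The index is then the Pfaffian--Bott index: the sign of the Pfaffian, normalized to be $+1$ at $H=(0,0,I)$. The trivial values are $0$ and $+1$ respectively.

Over $\R$, the index is trivial by definition for $k\le3$. For $k=4$ it is half the signature of $\sum_rH_r\otimes\Gamma_r$. Here $\sigma_z,\sigma_x$ are the real Pauli matrices, $J_0=\sigma_z\sigma_x$, and
\begin{equation}\label{eq:gamma}
(\Gamma_1,\dots,\Gamma_5)=(\sigma_z\otimes1,\ \sigma_x\otimes1,\ iJ_0\otimes\sigma_z,\ iJ_0\otimes\sigma_x,\ J_0\otimes J_0).
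\end{equation}
For $k=1$ the index is trivial by definition over every $\A$. Each index is constant along paths of representations of $\cS^k_{1/12}$, and is trivial on exact representations.

For the torus, fix continuous real functions $f,g,h$ on the circle with $f^2+g^2+h^2=1$ and $gh=0$, such that
\[
F(z,w)=(f(w),\,g(w)+zh(w))
\]
is a map $T^2\to S^2\subset\R\times\C$ of degree one. For small $\delta$, the index of $(U_1,U_2)$ is that of the triple given by
\begin{equation}\label{eq:torus}
H_1=f(U_2),\qquad H_2+iH_3=g(U_2)+\tfrac12\bigl(U_1h(U_2)+h(U_2)U_1\bigr).
\end{equation}
Over $\C$ it agrees, up to sign, with the winding number of $t\mapsto\det(tU_1U_2+(1-t)U_2U_1)$ \cite{EL}.

\subsection{Main theorems}

We first record the one approximation theorem on which our proofs depend.

\begin{thm}[{\cite[Corollary 13]{Lor98}, \cite[Theorems 1.2 and 1.3]{LS}}]\label{thm:known}
For each $\epsilon>0$ there is $\delta>0$ such that any representation of $\cS^2_\delta$ over $\A$ with trivial index is within $\epsilon$ of a representation of $\cS^2_0$ over $\A$.
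\end{thm}

In the four new theorems, $C$ and $\delta_0$ are absolute positive constants.

\begin{thm}\label{thm:sphere}
Suppose $k=2$, or $\A=\R$ and $1\le k\le4$. A representation of $\cS^k_\delta$ over $\A$, with $\delta\le1/12$ and trivial index, is within $C\delta^{1/2}$ of a representation of $\cS^k_0$ over $\A$.
\end{thm}

\begin{thm}\label{thm:torus}
A representation of $\cT_\delta$ over $\A$, with $\delta\le\delta_0$ and trivial index, is within $C\delta^{1/2}$ of a representation of $\cT_0$ over $\A$. The same bound holds, with no index hypothesis, within the class of real orthogonal pairs and within the class of symplectic unitary pairs.
\end{thm}

\begin{thm}\label{thm:lin}
Let $A=(A_1,\dots,A_d)$ be self-adjoint matrices over $\A$, with $d\le4$ if $\A=\R$ and $d\le2$ otherwise. Then
\[
\dist(A)\le C\,\delta(A)^{1/2}.
\]
\end{thm}

The case $\A=\C$ of Theorem~\ref{thm:lin} is the result of \cite{KS}. Neither the exponent in these theorems nor the range of $d$ can be improved. All three follow from Theorem~\ref{thm:main}, which allows general polyhedra and a finite group of symmetries.

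The last theorem drops the sphere relation over $\C$ and $\HH$. Let $\mathcal O$ be the set of invertible Hermitian matrices of signature zero, in the complex case. In the quaternionic case, let it be the set of invertible Hermitian matrices that anticommute with $\mathcal C$ and have positive normalized Pfaffian. For a triple $A$, put
\[
\beta(A)=\sup_{\lambda\in\R^3}\dist\bigl(B(A-\lambda),\mathcal O\bigr).
\]
The matrix $B(A-\lambda)$ is the spectral localizer of \cite{Lor15}. The quantity $\beta$ is an analogue of the distance to invertibles used in \cite{KS}.

\begin{thm}\label{thm:triple}
For every self-adjoint triple $A$ over $\C$ or $\HH$,
\[
\tfrac13\beta(A)\le\dist(A)\le C\bigl(\delta(A)^{1/2}+\beta(A)\bigr).
\]
\end{thm}

So a triple of contractions is near a commuting triple exactly when $\delta(A)$ and $\beta(A)$ are both small.

The method of puncturing cells and retracting onto a skeleton comes from \cite{FR,ELP,LS}. Puncturing all cells of size $\delta^{1/2}$ at once is the strategy of \cite{KS} in the plane. The dilations of Section~\ref{sec:meas} are variants of constructions in \cite{Dav,HL,Has}. Qualitative versions of Lin's theorem with reflection symmetries appear in \cite{LS3,Her1}. We add two things. One is a principle that turns qualitative theorems for spheres into sharp bounds for polyhedra. The other is a way to trade two coordinates for one coordinate and a reflection.

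\section{Approximate joint measurements}\label{sec:meas}

It is convenient to treat all symmetries alike. Let $G$ be a finite group acting orthogonally on $\R^d$ and on a finite-dimensional \emph{real} Hilbert space $\cH$. A self-adjoint tuple $A$ is \emph{covariant} if $g(\xi\cdot A)g^{-1}=(g\xi)\cdot A$ for all $g\in G$ and $\xi\in\R^d$. Tuples over $\C$ or $\HH$ are the case where $G$ is $\{\pm1,\pm i\}$ or the quaternion group, acting trivially on $\R^d$. Constants $C$ may change from line to line, but never depend on $\cH$.

Let $X\subset\R^d$ be compact and invariant. An \emph{exact representation} of $X$ is a commuting covariant tuple with joint spectrum in $X$. A \emph{measurement} $\phi$ on $X$ is a finitely supported family $(E_x)_{x\in X}$ of positive operators with sum $I$. It is covariant if $gE_xg^{-1}=E_{gx}$. We write $\phi(f)=\sum_xf(x)E_x$, and $\phi(x)$ for the tuple of the $\phi(x_j)$.

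Define an isometry $V\colon\cH\to\bigoplus_x\cH$ by $V\xi=(E_x^{1/2}\xi)_x$, and put $P=VV^*$. If $\hat f$ multiplies the summand at $x$ by $f(x)$, then $\phi(f)=V^*\hat fV$. Set
\[
\nu(\phi,A)=\sup_{\|\xi\|=1}\Bigl(\sum_j\|(\hat x_jV-VA_j)\xi\|^2\Bigr)^{1/2}
=\Bigl\|\sum_{j,x}(x_j-A_j)E_x(x_j-A_j)\Bigr\|^{1/2}
\]
and $\nu(\phi)=\nu(\phi,\phi(x))$. Each of $\nu(\phi)$, $\|[P,\hat x_j]\|$ and $\|\phi(x)-A\|$ is at most $\nu(\phi,A)$.

Given probability vectors $p(x,\cdot)$, we can move $\phi$ to the measurement $\phi'$ with $E'_y=\sum_xp(x,y)E_x$. The triangle inequality gives
\begin{equation}\label{eq:move}
\nu(\phi',A)\le\nu(\phi,A)+\Bigl\|\sum_{x,y}p(x,y)|x-y|^2E_x\Bigr\|^{1/2}.
\end{equation}

\begin{lem}\label{lem:trunc}
Let $D$ act on $\bigoplus_x\cH$, with $\|[D,\hat x_j]\|\le s$ for all $j$. For $r>0$ there is $D_r$ with $\|D_r\|\le C\|D\|$ and $\|D-D_r\|\le Cs/r$, whose blocks satisfy $\|(D_r)_{xy}\|\le\|D_{xy}\|$ and vanish for $|x-y|\ge r$.
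\end{lem}

\begin{proof}
Fix a smooth function $\chi(x)=\int b(\eta)e^{i\eta\cdot x}d\eta$, supported in the unit ball, with $0\le\chi\le1$ and $\chi(0)=1$. Put $(D_r)_{xy}=\chi((x-y)/r)D_{xy}$. On the complexification,
\[
D_r=\int b(\eta)\,e^{i\eta\cdot\hat x/r}De^{-i\eta\cdot\hat x/r}\,d\eta .
\]
Now use $\|[D,e^{ia}]\|\le\|[D,a]\|$ for self-adjoint $a$.
\end{proof}

\begin{lem}\label{lem:mult}
If $f,g\colon X\to\R$ are $\Lambda$-Lipschitz and bounded by $1$, then
\[
\|\phi(fg)-\phi(f)\phi(g)\|\le C\Lambda\,\nu(\phi).
\]
\end{lem}

\begin{proof}
Round $f$ down to a multiple of $\Lambda r$. The truncation $P_r$ is block tridiagonal with respect to the level sets of the rounded function. Hence $\|[P_r,\hat f]\|\le C\Lambda r$, and
\[
\|[P,\hat f]\|\le C(\Lambda r+\nu(\phi)/r).
\]
Optimizing $r$ gives $C(\Lambda\nu(\phi))^{1/2}$. The same holds for $g$, and $\phi(fg)-\phi(f)\phi(g)=V^*\hat f(I-P)\hat gV$.
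\end{proof}

By approximation, $\phi$ is almost multiplicative on any fixed compact subset of $C(X)$ once $\nu(\phi)$ is small.

\begin{lem}\label{lem:exist}
If $\delta(A)\le\delta$, there is a measurement $\phi_A$, supported where $|x_j|\le\|A_j\|+\delta^{1/2}$, with $\nu(\phi_A,A)\le C\delta^{1/2}$. If $A$ is covariant, there is a covariant measurement $\phi$ on $X$ with
\[
\nu(\phi,A)\le C\delta^{1/2}+\|\phi_A(\dist(\cdot,X)^2)\|^{1/2}.
\]
\end{lem}

\begin{proof}
If $\delta=0$, let $\phi_A$ be the spectral measure. Otherwise put $s=\delta^{1/2}$, and fix a real $\rho\in C_c^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\rho(x-l)^2=1$. For $l\in\mathbb Z^d$ let
\[
M_l=\rho(A_d/s-l_d)\cdots\rho(A_1/s-l_1),\qquad E_{sl}=M_l^*M_l.
\]
The function $F_\theta(x)=\sum_{l\in\mathbb Z}\rho(x-l)e^{il\theta}$ has an expansion $\sum_nc_n(\theta)e^{i(\theta+2\pi n)x}$, with $\sum_n(1+|n|)|c_n(\theta)|$ bounded for $\theta\in[0,2\pi]$. So $\|[A_j,F_\theta(A_i/s)]\|\le C\delta/s$. By Parseval's identity, the column with entries $[A_j,\rho(A_i/s-l)]$, $l\in\mathbb Z$, has norm at most $C\delta/s$.

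In the column $(M_l(sl_j-A_j))_l$, move $A_j$ past the $j-1$ rightmost factors of $M_l$. This costs at most $C\delta/s$. What remains has norm at most $s$, because of the support of $\rho$. This proves the first claim.

For the second, move each $E_x$ to a nearest point of $X$, apply \eqref{eq:move}, and average over $G$. Averaging does not increase $\nu(\cdot,A)^2$, which is convex and $G$-invariant.
\end{proof}

For bounded $A$ and a fixed polynomial $p$, with any ordering of its variables, we have $\|\hat pV-Vp(A)\|\le C\delta^{1/2}$. Since $\dist(x,S^k)\le\bigl||x|^2-1\bigr|$, we obtain
\begin{equation}\label{eq:half}
\nu(\phi,A)\le C\delta^{1/2}
\end{equation}
when $X=S^k$ and $A$ represents $\cS^k_\delta$ with $\delta\le1$. The same holds when $X$ is a product of circles and $A$ lists the real and imaginary parts of unitaries. It also holds when $X\supseteq[-1,1]^d$ and the $A_j$ are contractions.

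\section{From spheres to polyhedra}\label{sec:poly}

\subsection{The general theorem}

We call $X$ a \emph{polyhedron} if it is identified, by an equivariant bi-Lipschitz homeomorphism, with a finite simplicial complex $K$ on which $G$ acts simplicially. After a barycentric subdivision, the vertices of each simplex are ordered compatibly with faces and with $G$. The stabilizer $G_\sigma$ of a simplex $\sigma$ then fixes $\sigma$ pointwise.

The commutant of $G_\sigma$ on $\cH$ is a direct sum of algebras $\mathbf M_n(\A)$. Call $\sigma$ \emph{real} if only $\A=\R$ occurs. With $k=\dim X$, we assume
\begin{equation}\label{eq:D}
k\le2,\quad\text{or}\quad k\le4\text{ and all simplices of dimension}\ge2\text{ are real}.\tag{D}
\end{equation}

Fix a Lipschitz map $q\colon\Delta^k\to S^k$ that induces a homeomorphism $\Delta^k/\partial\Delta^k\cong S^k$. For each $k$-simplex $\sigma$ choose any affine chart $\alpha\colon\Delta^k\to\sigma$. Let $q_\sigma\colon X\to S^k$ be $q\circ\alpha^{-1}$ on $\sigma$ and the base point elsewhere. If $\phi$ is covariant and $\nu(\phi)$ is small, then $\phi(q_\sigma)$ represents $\cS^k_{1/12}$ and commutes with $G_\sigma$. The \emph{index of $\phi$ at $\sigma$} is trivial if the index of this tuple is trivial in every summand of the commutant. There is no index when $k=0$.

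\begin{thm}\label{thm:main}
There are $\varepsilon_0,c,C>0$, depending only on $G$ and the polyhedron $X$, with the following property. Assume \eqref{eq:D}, and let $\phi$ be a covariant measurement on $X$ with $\nu(\phi)\le\varepsilon_0$. If the index of $\phi$ is trivial at every $k$-simplex, then $\phi(x)$ is within $C\nu(\phi)$ of an exact representation of $X$. Otherwise its distance to every exact representation is at least $c$.
\end{thm}

The last assertion is routine. If $\nu(\phi)$ is small and $\phi(x)$ is near an exact representation $A'$, then polynomial approximation shows that $\phi(q_\sigma)$ is near $q_\sigma(A')$, whose index is trivial. The rest of this section proves the upper bound.

\subsection{Ultraproducts}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Limits are taken along $\omega$, and ``most $n$'' means all $n$ in a set belonging to $\omega$. For a sequence of spaces $\cH_n$ with $G$-actions, let
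\[
\cQ=\prod B(\cH_n)\Big/\{(b_n):\|b_n\|\to0\}.
\]
Invariant or covariant tuples in $\cQ$ have representatives of the same kind, by averaging. A commuting tuple on a sphere in $\cQ$ has trivial index if its representatives do for most $n$.

\begin{prop}\label{prop:spheres}
Let $G_0\subseteq G$ be a subgroup. Let $H$ be a commuting, self-adjoint, $G_0$-invariant $(k+1)$-tuple in $\cQ$, with $\sum H_r^2=I$ and trivial index. Suppose $k\in\{1,2\}$, or $k\in\{3,4\}$ and the commutants of $G_0$ have only real summands. Then $H$ is represented by $G_0$-invariant representations of $\cS^k_0$.
\end{prop}

For $k=1$, form $H_1+iH_2$ on the complexification of $\cH_n$. Its polar part is a complex symmetric unitary commuting with $G_0$, whose real and imaginary parts are the required pair. For $k=2$, apply Theorem~\ref{thm:known} in each summand of the commutant.

The cases $k=3,4$ are proved in Section~\ref{sec:real}. That proof uses Theorem~\ref{thm:main} only in dimensions at most two, where only the cases $k\le2$ of the proposition are needed.

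Now let $L_n$ be finite $k$-dimensional $G$-complexes with vertices in $\R^d$, whose stabilizers fix simplices pointwise. Suppose there are scales $\ell_n$ such that distinct vertices are at least $\ell_n/C$ apart, and adjacent vertices at most $C\ell_n$ apart. The degrees are then bounded. So the ultraproduct $L$, whose simplices are sequences of simplices modulo $\omega$, is a locally finite complex. Write $t_v\in C_0(|L|)$ for its barycentric coordinates. Write $N_R(v)$ for the finite set of vertices $w$ with $|w_n-v_n|\le R\ell_n$ for most $n$.

A family in $\cQ$ indexed by simplices of $L$ is \emph{internal} if it comes from uniformly bounded families indexed by simplices of the $L_n$. We use two facts about such families.
\begin{itemize}
\item A relation that holds for all indices in $L$ holds for the representatives with an error tending to zero \emph{uniformly} in the indices. To see this, choose the worst index for each $n$.
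\item A fixed continuous function of finitely many commuting internal families is internal. Indeed, for a commuting tuple $[A_n]$ in $\cQ$, Lemma~\ref{lem:exist} gives $f([A_n])=[\phi_{A_n}(f)]$.
\end{itemize}

A \emph{local representation} of $L$ is an equivariant $*$-homomorphism $\varphi\colon C_0(|L|,\R)\to\cQ$ for which the family $a_v=\varphi(t_v)$ is internal. Its index at a $k$-simplex $\sigma$ is that of $\varphi(q_\sigma)$, formed using the unitization.

Consider families of positive elements, indexed by the vertices, whose finite sums are at most $I$. Two such families $(a_v)$ and $(b_v)$ are \emph{close} if for some $R$ and all $v$,
\begin{equation}\label{eq:close}
a_v\sum_{w\in N_R(v)}b_w=a_v,\qquad b_v\sum_{w\in N_R(v)}a_w=b_v.
\end{equation}
Positivity then gives $a_vb_w=0$ for $w\notin N_R(v)$. Hence $R$ may be increased, and closeness is transitive.

\subsection{Removing cells}

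Let $\sigma$ be a $k$-simplex of $L$, with $k\ge1$. Let $r$ be the radial projection onto $\partial\sigma$ from the barycenter, and put $h=h_\sigma=(k+1)\min_{v\in\sigma}t_v$. Then $h$ vanishes outside the open simplex, and on $\sigma$ we have
\[
(1-h)\,t_v\circ r=t_v-\frac h{k+1}.
\]
An \emph{angle} for $\varphi$ at $\sigma$ is a tuple $(\theta_v)_{v\in\sigma}$ in $\cQ$ with two properties. First, it is represented by $G_\sigma$-invariant, commuting, positive operators with sum $I$ and product $0$. These are the barycentric coordinates of an exact representation of $\partial\sigma$. Second,
\begin{equation}\label{eq:angle}
[\theta_v,\varphi(h)]=0,\qquad \theta_v\,\varphi\bigl(h(1-h)\bigr)=\varphi\Bigl(h\Bigl(t_v-\frac h{k+1}\Bigr)\Bigr).
\end{equation}

\begin{lem}\label{lem:remove}
Suppose $(\theta_{\sigma,v})$ is an internal covariant family of angles for $\varphi$, one at each $k$-simplex. Then
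\[
a'_v=a_v+\sum_{\sigma\ni v}\varphi(h_\sigma)\Bigl(\theta_{\sigma,v}-\frac1{k+1}\Bigr)
\]
defines a local representation of the $(k-1)$-skeleton. The family $(a'_v)$ commutes with $(a_v)$ and is close to it.
\end{lem}

\begin{proof}
The family is internal and covariant. Put $y_{\sigma,v}=\varphi(h_\sigma)\theta_{\sigma,v}$. For fixed $\sigma$ these elements are positive and commute, with sum $\varphi(h_\sigma)$ and product $0$. Those for different simplices are orthogonal.

We have $y_{\sigma,v}a_w=\theta_{\sigma,v}\varphi(h_\sigma t_w)$. This vanishes if $w\notin\sigma$. If $w\in\sigma$, then \eqref{eq:angle} shows that $\varphi(h_\sigma t_w)$ commutes with $\theta_{\sigma,v}$, so the product is self-adjoint. Thus all the $a_w$ and $y_{\sigma,v}$ commute.

Let $\chi$ be a character of the algebra they generate. Since $0\le y_{\sigma,v}\le\varphi(h_\sigma)$, the map $\chi\circ\varphi$ is nonzero, and so is evaluation at some $x\in|L|$. If $x$ is in the $(k-1)$-skeleton, put $x'=x$. If $x$ is interior to a $k$-simplex $\sigma$, let $x'\in\partial\sigma$ have coordinates $\chi(y_{\sigma,v})/h_\sigma(x)$. In either case \eqref{eq:angle} gives $\chi(a'_v)=t_v(x')$ for all $v$. So the $a'_v$ define a homomorphism on the $(k-1)$-skeleton. As $x$ and $x'$ lie in a common simplex, \eqref{eq:close} holds.
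\end{proof}

\begin{lem}\label{lem:proj}
Suppose the $L_n$ satisfy \eqref{eq:D}, and $\varphi$ has trivial index at every $k$-simplex. Then $(a_v)$ is close to an internal covariant family of mutually orthogonal projections.
\end{lem}

\begin{proof}
Let $\sigma$ be a $k$-simplex, $k\ge1$. By Proposition~\ref{prop:spheres}, $\varphi(q_\sigma)$ is represented by exact invariant representations of $S^k\cong\sigma/\partial\sigma$. Evaluate the functions $t_v\circ r$ on these, defining $r$ arbitrarily at the barycenter and at the base point. The functions $h$ and $h(1-h)\,t_v\circ r$ are continuous on $\sigma/\partial\sigma$, so the result satisfies \eqref{eq:angle}. Thus each simplex has an angle.

We need an internal family of angles. Fix covariant representatives of the internal families occurring in \eqref{eq:angle}. For each $n$ and each $k$-simplex of $L_n$, the invariant exact representations of its boundary form a nonempty compact set. Choose one that minimizes the total error in \eqref{eq:angle}. Do this for one simplex in each orbit, and transport the choice by $G$. Along any sequence of simplices the minimal error tends to zero, because an angle exists. So these choices give an internal family of angles.

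Apply Lemma~\ref{lem:remove} and repeat. By \eqref{eq:D}, each lower-dimensional simplex to be removed is an edge, or is real of dimension two or three. Its index is therefore trivial. We end with a local representation of the vertex set, which is a family of orthogonal projections.
\end{proof}

\subsection{Rounding}

The next lemma turns these local relations into a norm estimate, with a constant that does not depend on the number of cells.

\begin{lem}\label{lem:round}
Let $\psi_n=(e_{n,v})_v$ be covariant measurements on the vertices of $L_n$. Let $A_n$ be covariant tuples with $\nu(\psi_n,A_n)\le C\ell_n$. Suppose $(e_v)$ is close to an internal covariant family $(p_v)$ of orthogonal projections. Then there is $C'$ such that, for most $n$, the tuple $A_n$ is within $C'\ell_n$ of an exact representation of the vertex set.
\end{lem}

\begin{proof}
Represent the $p_v$ by covariant families of projections, and drop $n$ from the notation. Let $V$ and $P$ belong to $\psi$. Put $\mathcal K=\bigoplus_vp_v\cH$, and let $D_j$ multiply its summand at $v$ by the coordinate $v_j$. With $R$ as in \eqref{eq:close}, define $\Phi\colon\bigoplus_w\cH\to\mathcal K$ by
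\[
\Phi_{vw}=p_ve_w^{1/2}\quad\text{if }|v-w|\le R\ell,\qquad \Phi_{vw}=0\quad\text{otherwise}.
\]
Each row and column has boundedly many nonzero blocks. Hence $\|\Phi\|\le C$ and $\|D_j\Phi-\Phi\hat x_j\|\le C\ell$.

In $\cQ$, closeness gives
\[
(\Phi\Phi^*)_{vv'}=p_vp_{v'},\qquad(\Phi^*\Phi)_{ww'}=e_w^{1/2}e_{w'}^{1/2}=P_{ww'}.
\]
So the blocks of $\Phi\Phi^*-I$ and of $D=\Phi^*\Phi-P$ tend to zero uniformly. The first matrix has boundedly many nonzero blocks in each row and column, so its norm tends to zero.

For the second, note that $\|[D,\hat x_j]\|\le C\ell$. Apply Lemma~\ref{lem:trunc} with $r=b\ell$. For fixed $b$, the matrix $D_r$ has boundedly many nonzero blocks in each row and column, so $\|D_r\|\to0$. Also $\|D-D_r\|\le C/b$. Since $b$ is arbitrary, $\|D\|\to0$.

The equivariant map $T=\Phi V\colon\cH\to\mathcal K$ therefore satisfies
\[
\|T^*T-I\|\to0,\qquad\|TT^*-I\|\to0,\qquad\|D_jT-TA_j\|\le C\ell.
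\]
The last bound gives $\|[T^*T,A_j]\|\le C\ell$. By the binomial series, the same holds with $(T^*T)^{-1/2}$ in place of $T^*T$. So $W=T(T^*T)^{-1/2}$ is an equivariant isometry onto $\mathcal K$ with $\|D_jW-WA_j\|\le C\ell$. The tuple $(W^*D_jW)_j$ is the required representation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose the upper bound fails. Then there are $\phi_n$ with trivial indices and $\varepsilon_n=\nu(\phi_n)\le1/n$, such that $A_n=\phi_n(x)$ is farther than $n\varepsilon_n$ from every exact representation. We have $\varepsilon_n>0$, since otherwise $A_n$ is exact. Put
\begin{equation}\label{eq:scale}
m_n=\bigl\lceil n^{-1/2}\varepsilon_n^{-1}\bigr\rceil,\qquad\ell_n=1/m_n.
\end{equation}
Then $m_n\varepsilon_n\to0$ and $\ell_n\le n^{1/2}\varepsilon_n$.

Let $L_n$ be the $m_n$-th edgewise subdivision of $K$ \cite{EG}. That is, identify each ordered simplex with $\{1\ge y_1\ge y_2\ge\dots\ge0\}$, and cut along the hyperplanes where some $y_i$ or $y_i-y_j$ is a multiple of $\ell_n$. This triangulation is invariant, and its simplices have finitely many shapes up to scale. A small simplex has the same stabilizer as the smallest simplex of $K$ containing it, so \eqref{eq:D} persists.

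The coordinates $t_v$ are $Cm_n$-Lipschitz. By Lemma~\ref{lem:mult}, the elements $a_v=[\phi_n(t_{v_n})]$ define a local representation $\varphi$ of $L$.

We check its indices. Let $\tau$ be a $k$-simplex of $L_n$ inside $\sigma\in K$, with a chart oriented like that of $\sigma$. The two charts are joined by a path of affine embeddings $\alpha_t\colon\Delta^k\to\sigma$ whose inverses are $Cm_n$-Lipschitz. To construct it, shrink both charts toward the barycenter of $\tau$ until their size is a small fixed multiple of $\ell_n$. Then join them inside $\tau$, using that $\mathrm{GL}_k^+(\R)$ is connected and that only finitely many shapes occur.

Extend each $q\circ\alpha_t^{-1}$ to $X$ by the base point. These maps are $G_\sigma$-invariant and $Cm_n$-Lipschitz. By Lemma~\ref{lem:mult}, applying $\phi_n$ gives a path of representations of $\cS^k_{1/12}$ for large $n$. So $\phi_n(q_\tau)$ has trivial index, as $\phi_n(q_\sigma)$ does.

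Lemma~\ref{lem:proj} now applies. By \eqref{eq:move} with $p(x,v)=t_v(x)$, the measurement $\psi_n=(\phi_n(t_v))_v$ satisfies $\nu(\psi_n,A_n)\le C\ell_n$. By Lemma~\ref{lem:round}, $A_n$ is within $C'n^{1/2}\varepsilon_n$ of an exact representation for most $n$. This is a contradiction.\qed

\section{Real matrices in dimensions three and four}\label{sec:real}

\subsection{Doubling}

A self-adjoint tuple $(Y_1,\dots,Y_m,X_1,\dots,X_j)$ has \emph{type $(m,j)$} if it comes with commuting orthogonal operators $J_1,\dots,J_m$ of square $-I$, such that $J_a$ anticommutes with $Y_a$ and commutes with every other entry. This is covariance for $G=\mathbb Z_4^m$, acting by reflections in the mirrors $\{y_a=0\}$.

A commuting tuple in $\cQ$ \emph{lifts} if it is represented by commuting tuples of the same type. The tuples that lift form a norm-closed set, and this set is preserved by equivariant continuous functional calculus.

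\begin{lem}\label{lem:twoD}
A commuting tuple of type $(m,j)$ in $\cQ$ lifts if its joint spectrum lies in a polyhedron $X$ of dimension at most two with no $2$-simplex inside a mirror.
\end{lem}

\begin{proof}
Lemma~\ref{lem:exist} gives covariant measurements on $X$ with $\nu(\phi_n,A_n)\to0$, where the $A_n$ represent the tuple. The stabilizer of a $2$-simplex acts by $\pm I$. So every $2$-simplex is real and has trivial index. Apply Theorem~\ref{thm:main}.
\end{proof}

In particular, all commuting tuples of type $(2,0)$ lift. So do those of type $(2,1)$ whose spectrum lies on the sphere.

When $j\ge2$, the \emph{double} of a tuple acts on $\cH\otimes\R^2$. We replace $X_1,X_2$ by
\[
Y=X_1\otimes\sigma_z+X_2\otimes\sigma_x,\qquad\text{with } J=1\otimes J_0,
\]
and tensor everything else with the identity. The double has type $(m+1,j-2)$, and
\begin{equation}\label{eq:square}
Y^2=(X_1^2+X_2^2)\otimes1+[X_1,X_2]\otimes J_0.
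\end{equation}
So doubling preserves commutativity and the sphere relation.

For a tuple of type $(1,3)$ on the sphere, define its index to be half the signature of
\begin{equation}\label{eq:dirac}
Y_1+iJ_1Y+J_1JX_3,
\end{equation}
on the complexification of the doubled space. The three summands anticommute when the tuple commutes. By \eqref{eq:gamma}, a real representation of the four-sphere has the same index as its double.

\begin{lem}\label{lem:hole}
Let $A$ be a commuting tuple of type $(m,j)$ in $\cQ$ whose double lifts. Assume one of the following:
\begin{enumerate}
\item $m=0$;
\item $(m,j)=(1,2)$;
\item $(m,j)=(1,3)$, the spectrum lies on the sphere, and the index is zero.
\end{enumerate}
Put $R=(X_1^2+X_2^2)^{1/2}$. Then there are self-adjoint $u_1,u_2\in\cQ$, commuting with each other, with $A$ and with the $J_a$, such that $u_1^2+u_2^2=I$ and $X_i=u_iR$.
\end{lem}

\begin{proof}
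Work first with a commuting lift of the double, normalized to lie on the sphere in case (3). We construct a self-adjoint involution $S$ that anticommutes with $J$, commutes with the lifted tuple and the other $J_a$, and satisfies $Y=S|Y|$. On $(\ker Y)^\perp$ take $S=\sign Y$.

In case (1), split $\ker Y$ into joint eigenspaces of the other entries. On each of them $J$ is a complex structure. Take $S$ to be a complex conjugation.

In cases (2) and (3), do the same on the part of $\ker Y$ where $Y_1>0$. Transport this choice by $J_1$ to the part where $Y_1<0$. There remains $W=\ker Y\cap\ker Y_1$.

The operator $\gamma=J_1J$ is a self-adjoint involution. It has trace zero, since it anticommutes with $1\otimes\sigma_z$. It also anticommutes with $Y$ and $Y_1$, so its trace on $W^\perp$ is zero. Hence $\tr(\gamma|_W)=0$.

In case (3), the same anticommutation shows that $\gamma X_3$ has trace zero on $W^\perp$. The matrix \eqref{eq:dirac} is an involution whose first two summands are traceless. Its signature is therefore $\tr(\gamma X_3|_W)$, and this vanishes for most $n$. Since $X_3^2=I$ on $W$, the trace of $\gamma$ vanishes on each of the two eigenspaces of $X_3|_W$.

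So on $W$ in case (2), and on each of these eigenspaces in case (3), the eigenspaces of $\gamma$ have equal dimension. They are complex vector spaces under $J_1$. Let $S$ be a $J_1$-linear self-adjoint involution exchanging them. It anticommutes with $J=-J_1\gamma$, as required.

A self-adjoint operator anticommuting with $J$ has the form $u_1\otimes\sigma_z+u_2\otimes\sigma_x$ with $u_i$ self-adjoint. By \eqref{eq:square}, $S^2=I$ says that $u_1,u_2$ commute and $u_1^2+u_2^2=I$. In $\cQ$ we have $|Y|=R\otimes1$, so the remaining properties of $S$ give the claims.
\end{proof}

Given $s>0$, we may now replace $X_i$ by $u_i\max(R,s)$. The tuple still commutes, keeps its type, and moves by at most $s$. The joint spectrum of $(X_1,X_2)$ now misses the open disk of radius $s$, and is unchanged outside the closed disk. We call this \emph{puncturing} at the origin.

\subsection{Cubes and spheres}

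\begin{prop}\label{prop:cubes}
Every commuting tuple in $\cQ$ of type $(1,2)$ or $(0,4)$ lifts.
\end{prop}

\begin{proof}
Scale the tuple so that its entries are contractions, and first take type $(1,2)$. The double of any such tuple has type $(2,0)$ and lifts. After a translation, Lemma~\ref{lem:hole} therefore lets us puncture $(X_1,X_2)$ at any point.

Cover the spectrum of $(X_1,X_2)$ by a finite square grid of mesh $\eta$, with $1$-skeleton $\Xi$. Puncture at the center of each square in turn, with $s$ so small that the total movement is below $\eta$. Then retract the punctured squares onto their boundaries by functional calculus. The new tuple is within $C\eta$ of the old one, and has spectrum in $[-1,1]\times\Xi$. It lifts by Lemma~\ref{lem:twoD}. Let $\eta\to0$.

The double of a tuple of type $(0,4)$ has type $(1,2)$, and so lifts. We can thus move the spectrum of $(X_1,X_2)$ into $\Xi$ as before. We then do the same for $(X_3,X_4)$, which leaves $X_1$ and $X_2$ unchanged. The spectrum now lies in $\Xi\times\Xi$, and Lemma~\ref{lem:twoD} applies again.
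\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spheres} for $k=3,4$]
Treat each summand of the commutant separately, so that $G_0$ is trivial. A commuting lift of a tuple on a sphere can be normalized to lie on that sphere. So the case $k=3$ follows from Proposition~\ref{prop:cubes}.

Next consider a tuple of type $(1,3)$ on the sphere, with index zero. Its double lifts by Lemma~\ref{lem:twoD}. Puncture it using Lemma~\ref{lem:hole}(3), and normalize. The resulting tuple is arbitrarily near the original, and its spectrum misses the pole $x_3=1$. Stereographic projection from that pole is equivariant and gives a tuple of type $(1,2)$, which lifts. Projecting back and letting $s\to0$ shows that the original tuple lifts.

Finally, let $H$ have type $(0,5)$, lie on the sphere, and have index zero. Its double lifts by the last paragraph. Puncture using Lemma~\ref{lem:hole}(1), normalize, and project stereographically. This gives a tuple of type $(0,4)$, which lifts. Hence $H$ lifts.
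\end{proof}

Theorem~\ref{thm:main} is now proved in full.

\section{The sphere, the torus and the cube}

In each proof below we may assume $\delta$ is small, by enlarging $C$. We take a measurement $\phi$ satisfying \eqref{eq:half}. By Theorem~\ref{thm:main}, it is enough to check that its indices are trivial.

A fixed homotopy of maps $X\to S^k$ is a compact family. By Lemma~\ref{lem:mult}, for small $\delta$ the measurement $\phi$ carries it to a path of representations of $\cS^k_{1/12}$. So we may replace each of the finitely many $q_\sigma$ by a map homotopic to it through $G_\sigma$-invariant maps.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Choose charts so that each $q_\sigma$ has degree one. By Hopf's theorem it is homotopic to the identity. The tuple $\phi(x)$ is within $C\delta^{1/2}$ of $H$, so it has trivial index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
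Again choose each $q_\sigma$ of degree one, so that it is homotopic to $F$. Approximating $f,g,h$ by trigonometric polynomials shows that $\phi(F)$ is near the triple \eqref{eq:torus} for small $\delta$. So its index is trivial.

Orthogonal and symplectic pairs are those commuting with an antiunitary $\Theta$ of square $I$ or $-I$. Let $G$ be generated by $i$ and $\Theta$, with $\Theta$ acting on the torus by $(z,w)\mapsto(\bar z,\bar w)$. Every $2$-simplex has stabilizer $\{\pm1,\pm i\}$, so the relevant index is the complex Bott index. It vanishes because $\det(tU_1U_2+(1-t)U_2U_1)$ is real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Both sides are homogeneous, so assume $\max\|A_j\|=1$ and take $X=[-1,1]^d$. Every $q_\sigma$ is null-homotopic.
\end{proof}

The same argument gives a sharp form of Lin's theorem with symmetries. It covers the ten Altland--Zirnbauer classes, for which the qualitative statement is due to Herrera \cite{Her1}.

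\begin{cor}\label{cor:plane}
Let a finite group $G$ act orthogonally on $\R^2$. Every covariant pair $A$ is within $C_G\,\delta(A)^{1/2}$ of a commuting covariant pair.
\end{cor}

\begin{proof}
Scale as before, and let $X$ be an invariant convex polygon containing $[-1,1]^2$. The stabilizer of a $2$-simplex acts trivially on the plane. So any null-homotopy of $q_\sigma$ is $G_\sigma$-invariant.
\end{proof}

Taking $X=T^3$ shows likewise that three complex symmetric unitaries with commutators at most $\delta$ are within $C\delta^{1/2}$ of commuting ones. No index hypothesis is needed.

\subsection*{Sharpness}

Suppose a commuting pair is within $\eta$ of $(s\sigma_z,s\sigma_x)$. Expanding the commutator gives $2s^2\le4s\eta+2\eta^2$, so $\eta\ge(\sqrt2-1)s$. This applies to
\[
\bigl(s\sigma_z,\ s\sigma_x,\ \sqrt{1-2s^2}\,I\bigr)\quad\text{and}\quad\bigl(\sqrt{1-s^2}+is\sigma_z,\ \sqrt{1-s^2}+is\sigma_x\bigr).
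\]
These represent $\cS^2_\delta$ and $\cT_\delta$ with $\delta=2s^2$. They are defined over $\R$, and hence over every $\A$. Letting $s\to0$ shows that their indices are trivial. So the exponent $1/2$ is optimal in each class.

Over $\C$ and $\HH$ there are representations of $\cS^2_\delta$ with nontrivial index for arbitrarily small $\delta$ \cite[\S1.6]{LS}. These stay a fixed distance from all commuting triples. Over $\R$ there are such sequences of five symmetric contractions \cite[\S6]{BLR}. So Theorem~\ref{thm:lin} fails for every larger $d$.

The dimension bounds in Theorem~\ref{thm:main} are also sharp. Any polyhedron of larger dimension contains a cube into which the measurements for these examples can be pushed. They remain far from exact representations, although every index vanishes because the cube is contractible.

\section{Triples with no polynomial relation}

We prove Theorem~\ref{thm:triple}. If $A'$ is a commuting triple, then $B(A'-\lambda)\in\mathcal O$ for $\lambda$ outside its finite joint spectrum. So $B(A'-\lambda)$ is in the closure of $\mathcal O$ for all $\lambda$. As $\|B(A)-B(A')\|\le3\|A-A'\|$, the lower bound follows.

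For the upper bound, put $\varepsilon=\delta(A)^{1/2}+\beta(A)$, which we may assume is positive. For $\mu\in\C$ let
\[
Y=\begin{bmatrix}0&A_1+iA_2-\mu\\A_1-iA_2-\bar\mu&0\end{bmatrix},\qquad
Z=\begin{bmatrix}A_3&0\\0&A_3\end{bmatrix},\qquad
\gamma=\begin{bmatrix}I&0\\0&-I\end{bmatrix}.
\]
Then $B(A-\lambda)=Y+\gamma(Z-t)$ for $\lambda=(\mu,t)$. Over $\HH$, the antiunitary $\tilde\Theta=\gamma\mathcal C$ has square $-I$. It commutes with $Y$ and $Z$ and anticommutes with $\gamma$.

\begin{lem}\label{lem:match}
For each $\mu$ there are a unitary $u$, self-dual if $\A=\HH$, and a Hermitian matrix $Y''$ such that
\[
\|[u,A_3]\|\le C\varepsilon,\qquad\|Y-Y''\|\le C\varepsilon,
\]
and such that $S=\left[\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right]$ commutes with $Y''$ and satisfies $Y''=S|Y''|$.
\end{lem}

\begin{proof}
Apply Corollary~\ref{cor:plane} to $(Y,Z)$, with the group generated by $i$ and $\gamma$, together with $\tilde\Theta$ if $\A=\HH$. We get commuting $Y',Z'$ with the same symmetries, within $C\delta(A)^{1/2}$ of $Y,Z$. For a suitable $s=C\varepsilon$, every
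\[
B_t=Y'+\gamma(Z'-t)
\]
is at distance less than $s$ from $\mathcal O$.

Let $W$ be the spectral subspace where $|Y'|\le s$. Put $Y''=0$ on $W$. On $W^\perp$ put $Y''=Y'$ and $S=\sign Y'$. On $W^\perp$ we have $B_t^2=Y'^2+(Z'-t)^2>s^2$. Scaling the second summand of $B_t$ to zero shows that $B_t$ has signature zero there.

The trace of $\gamma$ vanishes on $W^\perp$, and hence on $W$. So the eigenspaces $W_\pm$ of $\gamma|_W$ have the same complex dimension $p$. Let $z_1^\pm\le\dots\le z_p^\pm$ be the eigenvalues of $Z'$ on $W_\pm$, with orthonormal eigenvectors $\xi_i^\pm$.

\emph{The complex case.} We claim $|z_i^+-z_i^-|\le4s$. Suppose $z_i^--z_i^+>4s$, and let $t$ be the midpoint. On the $(p+1)$-dimensional span of $\xi_1^+,\dots,\xi_i^+,\xi_i^-,\dots,\xi_p^-$, we have $B_t\le-s$ as a quadratic form. Adding the negative subspace in $W^\perp$, we get $B_t\le-s$ on a subspace of more than half the dimension. This contradicts $\dist(B_t,\mathcal O)<s$. The other sign is handled in the same way. On $W$, let $S$ exchange $\xi_i^+$ and $\xi_i^-$.

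\emph{The quaternionic case.} Here $z_i^+=z_i^-=z_i$, and we take $\xi_i^-=\tilde\Theta\xi_i^+$. The part of $W^\perp$ where $\gamma=1$ carries the antiunitary $\sign(Y')\tilde\Theta$, of square $-I$. It therefore has even dimension, and so $p$ is even.

We claim $z_{2i}-z_{2i-1}\le4s$. Otherwise let $t$ be the midpoint. Then $B_t$ has no spectrum in $[-s,s]$, and has the same Pfaffian sign as $B''_t=Y''+\gamma(Z'-t)$. As a function of $t$, the Pfaffian of $iB''_t$ is $\prod_j(z_j-t)$ times a continuous factor that never vanishes. Its sign is trivial as $t\to-\infty$, and so is nontrivial at the midpoint. This again contradicts $\dist(B_t,\mathcal O)<s$. On $W$, let $S$ exchange $\xi^+_{2i-1}$ with $\xi^-_{2i}$, and $\xi^+_{2i}$ with $-\xi^-_{2i-1}$. Then $S$ commutes with $\tilde\Theta$.

In both cases $S$ is a Hermitian involution anticommuting with $\gamma$, and $\|[S,Z']\|\le4s$. Its upper right block is the required $u$.
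\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:triple}]
If the bound fails then, by homogeneity, there are triples of contractions $A_n$ with $\dist(A_n)>n\varepsilon_n$. In particular $\varepsilon_n<1/n$. Define $m_n$ and $\ell_n$ by \eqref{eq:scale}, and take measurements $\phi_n$ on $[-1,1]^3$ with $\nu(\phi_n,A_n)\le C\varepsilon_n$.

Triangulate $[-1,1]^2$ and $[-1,1]$ by standard grids of mesh $\ell_n$, with ultraproducts $L$ and $L'$. By Lemma~\ref{lem:mult}, functions of $(x_1,x_2)$ give a local representation $\varphi$ of $L$, with $a_v=\varphi(t_v)$. Functions of $x_3$ give a local representation $(b_w)$ of $L'$.

If $f'\in C_c^\infty(\R)$, then Fourier inversion gives
\[
\|f(a)T-Tf(b)\|\le C_f\|aT-Tb\|
\]
for self-adjoint $a,b$ and any $T$. Such $f$ are dense in $C[-\infty,\infty]$, and $m_n\varepsilon_n\to0$. Dropping $n$, we therefore have in $\cQ$, for all $f\in C[-\infty,\infty]$ and all sequences $t$ and $\mu$,
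\begin{equation}\label{eq:calc}
f(m(A_3-t))=\phi\bigl(f(m(x_3-t))\bigr),\qquad f(mY'')=f(mY)=\phi(f(y)).
\end{equation}
Here $y=\left[\begin{smallmatrix}0&z\\\bar z&0\end{smallmatrix}\right]$ and $z=m(x_1+ix_2-\mu)$. Let $\mathcal Z$ be the set of elements $f(m(A_3-t))$. It contains the $b_w$. It commutes with $\varphi$, and with the unitaries $u$ of Lemma~\ref{lem:match}.

For each triangle $\sigma$, take $\mu$ to be its barycenter. Using even and odd $f\in C_0(\R)$ in \eqref{eq:calc}, we find that $u$ commutes with $\varphi(f(|z|))$, and that
\[
u\,\varphi(f(|z|))=\varphi\bigl(f(|z|)\,z/|z|\bigr)\quad\text{if }f(0)=0.
\]
It follows that $u$ commutes with $\varphi(g(z))$ for all $g\in C_0(\C)$. It also follows that $u$ acts on $\varphi(g(z))$ as multiplication by $z/|z|$ when $g(0)=0$. So, identifying the circle radially with $\partial\sigma$, the unitary $u$ gives an angle at $\sigma$. These angles form an internal family.

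Lemma~\ref{lem:remove} gives a local representation $(a'_v)$ of the graph $L^{(1)}$ that commutes with $\mathcal Z$. Together with $(b_w)$, it defines a local representation of $L^{(1)}\times L'$, where each rectangle is cut along a diagonal. Its barycentric coordinates are close to $(a'_vb_w)$, and hence to $(a_vb_w)$.

Let $\tau$ be a triangle of this complex, lying over an edge $e$ of $L^{(1)}$. The restriction of the representation to the open edge gives a unital homomorphism on $C(e/\partial e)=C(S^1)$. This commutes with $f\mapsto f(m(A_3-t))$, where $t$ is the height of a vertex of $\tau$. So the tuple defining the index at $\tau$ is the image of a map $S^1\times[-\infty,\infty]\to S^2$ under a unital homomorphism into $\cQ$. Every such map is null-homotopic, so the index is trivial.

By Lemma~\ref{lem:proj}, $(a_vb_w)$ is close to a family of orthogonal projections. It is represented by the measurements $\psi_n=(\phi_n(t_vt_w))_{v,w}$, and $\nu(\psi_n,A_n)\le C\ell_n$ by \eqref{eq:move}. Lemma~\ref{lem:round} gives $\dist(A_n)\le C'n^{1/2}\varepsilon_n$ for most $n$, a contradiction.
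\end{proof}

\section{Maximum Wannier spread}

Theorem~\ref{thm:main} also makes the localization results of \cite[\S7]{LS} quantitative. Let $\hat X$ be a commuting self-adjoint tuple over $\A$ with joint spectrum in a polyhedron $X$. Let $\Pi$ be a projection over $\A$. Compressing the spectral measure of $\hat X$ gives a measurement $\phi$ on the range of $\Pi$.

\begin{cor}
Suppose $\dim X\le4$ if $\A=\R$, and $\dim X\le2$ otherwise. Suppose $\|[\Pi,\hat X_j]\|\le\varepsilon$ for all $j$, where $\varepsilon$ is below a constant depending on $X$, and that the indices of $\phi$ are trivial. Then the range of $\Pi$ has an orthonormal basis over $\A$ each of whose vectors $\mathbf b$ satisfies
\[
\sum_j\Bigl(\langle\hat X_j^2\mathbf b,\mathbf b\rangle-\langle\hat X_j\mathbf b,\mathbf b\rangle^2\Bigr)\le C_X\,\varepsilon^2.
\]
The index hypothesis is automatic if $\A=\R$ and $\dim X\le3$.
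\end{cor}

\begin{proof}
We have $\nu(\phi)\le\sqrt d\,\varepsilon$. So Theorem~\ref{thm:main} gives a commuting tuple within $C\varepsilon$ of $(\Pi\hat X_j\Pi)_j$. Take a basis of its joint eigenvectors. If $\mathbf b$ has joint eigenvalue $\lambda$, then $\|(\hat X_j-\lambda_j)\mathbf b\|\le(C+1)\varepsilon$. The square of this norm bounds the variance of $\hat X_j$.
\end{proof}

The order $\varepsilon^2$ is attained by the projection onto the sum of two sites at distance $2\varepsilon$.

\section{Discussion}

The exponents and the ranges of dimension above are optimal. The constants are not explicit, since they come from a compactness argument. We have not proved an analogue of Theorem~\ref{thm:triple} for five or more real matrices, or for four or more complex or quaternionic matrices.

Our Wannier bases are localized only in the second moment, but the sites and their multiplicities are arbitrary. For gapped, exponentially local Hamiltonians on $\ell^2(\mathbb Z^2)\otimes\C^n$ with zero Chern number, Bols \cite{Bols} obtains exponential localization.

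\end{document}
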